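\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}

\begin{document}
\title{Totally Real Fields of Every Degree\\ with Bounded Root Discriminant}
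\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is an absolute constant $C$ such that, for every $n$, some totally real number field of degree $n$ has discriminant at most $C^n$. At the cost of enlarging $C$, any given finite set of primes can be made to split completely as well. It follows that the critical determinant of the product of $n$ real linear forms has exponential order in every dimension. The fields are cut out by functions on a Golod--Shafarevich tower of curves over $\Q$. We find functions of bounded size using Bost's lower bound for the Faltings height, adjust their degree using Delsarte's inequality from coding theory, and prove irreducibility by a form of Runge's method that is uniform in the tower.
\end{abstract}

\section{Introduction}

Minkowski proved that the discriminant of a number field grows at least exponentially with the degree, and the class field towers of Golod and Shafarevich \cite{GS} show that exponential growth does occur. However, the degrees in such a tower are sparse and highly composite. What happens in other degrees, and above all in prime degree, is a long-standing problem; see Odlyzko's survey \cite{Odlyzko}. In this paper we solve it for totally real fields, which are the fields needed in the geometry of numbers.

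For a number field $K$ of degree $n$, write $d_K$ for its discriminant and $\rd(K)=|d_K|^{1/n}$ for its root discriminant. Given a finite set $S$ of places of $\Q$ containing $\infty$, let
\[
M_S(n)=\min\big\{\rd(K)\;\big|\;[K:\Q]=n\ \text{and every $v\in S$ splits completely in $K$}\big\}.
\]
Such fields exist by weak approximation, and $M_{\{\infty\}}(n)$ is the least root discriminant of a totally real field of degree $n$. Our main result is the following.

\begin{restatable}{thm}{Main}\label{thm:main}
Let $S$ be a finite set of places of $\Q$ containing $\infty$. There is a constant $C_S$ such that $M_S(n)\leq C_S$ for all $n\geq1$. In particular, there are totally real fields of every degree with absolutely bounded root discriminant.
\end{restatable}

\begin{remark}
Bounds of this kind were known along the degrees of a class field tower, with good constants \cite{Martinet,HM} and with many split primes \cite{HMR}. By forming composita with Martinet's tower, one bounds $M_{\{\infty\}}(n)$ by a constant times the odd part of $n$; see \cite[Lemma 8.6]{Wengiel}. For prime $n$ this gives only $O(n)$. A field of prime degree has no intermediate subfields, so it cannot be built in layers.
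\end{remark}

Theorem \ref{thm:main} determines the order of magnitude in a classical problem on linear forms. Minkowski showed that for any $n$ real linear forms of determinant $1$, there is a nonzero integer point at which $|L_1\cdots L_n|\leq n!/n^n$. This has been improved by exponential factors; see Rogers \cite{Rogers} and \cite{GL}. Examples in the opposite direction cannot be assembled from smaller dimensions, since the product vanishes on each summand of a direct sum. The first statement below shows that no improvement beyond an exponential factor is possible along any sequence of dimensions.

\begin{restatable}{cor}{Forms}\label{cor:forms}
There are absolute constants $c,C>0$ with the following properties.
\begin{enumerate}
\item For every $n\geq1$ there are real linear forms $L_1,\dots,L_n$ in $n$ variables, of determinant $1$, such that $|L_1(u)\cdots L_n(u)|\geq c^n$ for all nonzero $u\in\Z^n$.
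\item Every signature $(r_1,r_2)$ of positive even degree is that of a number field with root discriminant at most $C$.
\end{enumerate}
\end{restatable}

Our fields are fields of definition of points on curves. We use covers $X\to\PP^1$ over $\Q$, of degree $N=2^j$, whose ramification over $\Z$ is fixed and whose fibre at infinity consists of $N$ rational points. Towers of curves with such properties were recently obtained from the Golod--Shafarevich inequality by Keller and Pagano \cite{KP} and by Chenal \cite{Chenal}. We prove the version that we need, but claim no novelty for that principle.

Near infinity, $X$ has $N$ branches. Taking $N$ comparable to $n$, we construct a function that behaves on each branch like a polynomial of bounded degree and height with all of its roots real. For this the function must be controlled on \emph{every} branch, and an estimate on average would not suffice. The pigeonhole principle gives such control, but it does not allow us to prescribe the orders of the poles, on which the degree depends. The main new point is that we need not prescribe them. The leading coefficients of our functions form a code of high rate, and by a theorem of Delsarte such a code has so many distances that every degree is attained.

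In Section \ref{sec:curves} we construct the curves and the functions of bounded size. In Section \ref{sec:fields} we prove Theorem \ref{thm:main} and Corollary \ref{cor:forms}, and we end with some questions that remain open.

\section{Arithmetic of a Tower of Curves}\label{sec:curves}

Let $\pi$ be the prime counting function. Since $\pi(17r)=o(r)$, we may fix once and for all an integer $r\geq7$ such that
\begin{equation}\label{eq:r}
r+(2r-1)\big(\pi(17r)+1\big)<r^2/4.
\end{equation}
Let $2^e$ be the least power of $2$ with $2^e\geq r$, and set
\[
\mu=2^{e+3},\qquad q_j(t)=(t-j)(t-j-\mu),\qquad F=q_1q_2\cdots q_r,\qquad x=1/t.
\]
The polynomial $F$ has $2r$ distinct roots, all of them integers in $[1,17r]$. Let $U$ be the complement in $\PP^1_\Z$ of the zero locus of $F$. As $F$ is monic, $U$ contains the section $t=\infty$. All constants in this section depend only on $r$.

\begin{proposition}\label{prop:tower}
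For every power of two $N\geq2^r$, there is a Galois extension $L/\Q(t)$ of degree $N$ with the following properties.
\begin{enumerate}
\item There are $N$ places of $L$ above $t=\infty$, each with residue field $\Q$.
\item $L$ contains $\sqrt{q_1},\dots,\sqrt{q_r}$, and the ramification index over each root of $F$ is $2$.
\item The normalization $\mathcal{U}$ of $U$ in $L$ is \'etale over $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(U_{\bar\Q},\infty)$. It is free on generators $\gamma_1,\dots,\gamma_{2r-1}$. Let $W$ be the pro-$2$ group with generators $w_1,\dots,w_r$ and relations $w_j^2=1$. We write $\Phi$ for the Frattini subgroup, and we fix an embedding $\bar\Q\subset\bar\Q_2$.

We first define a surjection $\Pi\to W$ by patching over $\Q_2$, as in Harbater \cite{Harbater} and Liu \cite{Liu}. The closed discs $\Delta_j=\{|t-j|_2\leq2^{-e}\}$, for $1\leq j\leq r$, are pairwise disjoint. Let $\Delta_0$ be the complement in $\PP^1$ of the corresponding open discs. Wherever $|t-j|_2\geq2^{-e}$, we have $|\mu/(t-j)|_2\leq1/8$, so the binomial series gives a square root of $q_j/(t-j)^2$. Hence the double cover $Y_j\to\Delta_j$ defined by $\sqrt{q_j}$ is trivialized over $\Delta_j\cap\Delta_0$.

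Let $G$ be a finite quotient of $W$ by a subgroup of $\Phi(W)$. Glue the induced covers $\operatorname{Ind}_{\langle w_j\rangle}^G Y_j$ to the trivial cover $G\times\Delta_0$ using these trivializations. By rigid GAGA we obtain a $G$-cover $X_G\to\PP^1_{\Q_2}$, with a marked rational point above $\infty$. It is geometrically connected because the $w_j$ generate $G$. It is branched exactly over the roots of $F$, with index $2$, and it is trivial over $\Delta_0$. For $G=W/\Phi(W)$, it is the cover defined by $\sqrt{q_1},\dots,\sqrt{q_r}$. These pointed covers are compatible as $G$ varies, so they define a surjection $\varphi:\Pi\to W$.

The rational base point gives an action of $\Gal(\bar\Q/\Q)$ on $\Pi$. The roots of $F$ remain distinct modulo every prime $\ell>17r$, so the action is unramified at these primes by Grothendieck's specialization theorem \cite[XIII, \S2]{SGA1}. The action on $\Pi/\Phi(\Pi)$ is trivial, because the roots of $F$ are rational. Therefore the image of $\Gal(\bar\Q/\Q)$ in $\Aut(\Pi)$ is a pro-$2$ group. By counting the quadratic fields unramified at all $\ell>17r$, we see that this image is generated by $\pi(17r)+1$ elements $\sigma_\nu$.

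Let $\Gamma$ be the quotient of $W$ by the closed normal subgroup generated by all the elements $\varphi(\sigma_\nu\gamma_i)\varphi(\gamma_i)^{-1}$. These lie in $\Phi(W)$. Thus $\Gamma$ has generator rank $r$, and its relation rank is at most the left side of \eqref{eq:r}. A finite $2$-group of generator rank $r$ has relation rank greater than $r^2/4$, by the Golod--Shafarevich inequality \cite[\S3.9]{NSW}. So $\Gamma$ is infinite, and it has a quotient $G$ of order $N$ by a subgroup of $\Phi(\Gamma)$.

By construction, the map $\Pi\to G$ is Galois invariant. It therefore extends to a homomorphism on $\pi_1(U_\Q)=\pi_1(U_{\bar\Q})\rtimes\Gal(\bar\Q/\Q)$ that is trivial on the second factor. The corresponding cover $X\to\PP^1_\Q$ has a function field $L$ satisfying statement 1. As pointed covers, $X$ and $X_G$ are isomorphic over $\bar\Q_2$. The isomorphism is unique, so it is defined over $\Q_2$. This gives the ramification indices in statement 2. The quadratic subextension attached to $w_j$ is a constant twist of $\Q(t,\sqrt{q_j})$, and the twist is trivial since $\infty$ splits in it.

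By purity of the branch locus, it remains to show that $L$ is unramified at the generic point of each fibre of $U\to\operatorname{Spec}\Z$. The set $\Delta_0$ contains the locus where $|t-j|_2=1$ for all $j$. As $X$ is trivial there, $L$ embeds in the completion of $\Q(t)$ for the $2$-adic Gauss norm, which settles the fibre at $2$. Along the fibre at an odd prime $\ell$, the ramification is tame. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, each component of the cover over the strict henselization of $U$ at $(\ell,x)$ is obtained by adjoining a root of $\ell$. Setting $x=0$ and using statement 1, we find that this root has order one.
\end{proof}

From now on, $L$ is one of these fields and $X$ is its smooth projective curve. By the Riemann--Hurwitz formula, the genus $g$ of $X$ satisfies
\begin{equation}\label{eq:genus}
2g-2=(r-2)N.
\end{equation}
Let $\infty_1,\dots,\infty_N\in X(\Q)$ be the points above $\infty$. For $f\in L$, we write $f_i\in\Q((x))$ for the expansion of $f$ at $\infty_i$. Let $A$ be the integral closure of $\Z[t]$ in $L$, and let $\partial_j=\frac{1}{j!}(d/dt)^j$.

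\begin{lemma}\label{lem:ring}
The ring $A$ is a finitely generated projective $\Z[t]$-module, and it has the following properties.
\begin{enumerate}
\item The pullback of $\mathcal{U}$ to $\Z[[x]]$ is $\operatorname{Spec}\Z[[x]]^N$. In particular, $f_i\in\Z((x))$ for all $f\in A$.
\item If $w\in L$ and $\Tr_{L/\Q(t)}(wA)\subseteq\Z[t]$, then $Fw\in A$.
\item $F^j\partial_jf\in A$ for all $f\in A$ and $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $A$ is normal of dimension two, hence Cohen--Macaulay. It is finite over the regular ring $\Z[t]$, hence projective. The fibre of $\mathcal{U}$ over $x=0$ is a finite \'etale $\Z$-algebra with generic fibre $\Q^N$, so it is $\Z^N$. Statement 1 follows from Hensel's lemma, since for $f\in A$ the element $x^mf$ is integral over $\Z[x]$ when $m$ is large.

Because $A$ is projective and $F$ is monic, we have
\begin{equation}\label{eq:intersect}
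A=A[1/F]\cap(A\otimes\Q).
\end{equation}
The ring $A[1/F]$ is \'etale over $\Z[t,1/F]$. It is therefore its own trace dual. It is also stable under each $\partial_j$, since the Taylor homomorphism $t\mapsto t+\varepsilon$ lifts to it. At a point of $X$ above a root of $F$, the function $F$ has order $2$, the different has order $1$, and $d/dt$ lowers orders by at most $2$. Hence statements 2 and 3 hold in both rings on the right of \eqref{eq:intersect}.
\end{proof}

Let $v$ be a place of $\Q$, and let $\CC_v$ be the completion of an algebraic closure of $\Q_v$. Put $\beta=17r$. Suppose that $\xi\in\CC_v^*$ satisfies $|\xi|_v<1$ if $v$ is finite, and $|\xi|_v<1/\beta$ if $v=\infty$. Then the maps $f\mapsto f_i(\xi)$ on $A$ give the $N$ distinct points of $X(\CC_v)$ above $x=\xi$. For finite $v$ this follows from Lemma \ref{lem:ring}. For $v=\infty$ it holds because the disc $|x|<1/\beta$ contains no branch point. We denote these points by $P_i(\xi)$, and we say that $P_i(\xi)$ lies on the $i$-th \emph{branch} at $v$. If $\xi\in\Q_v$, then $P_i(\xi)\in X(\Q_v)$.

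We now measure the size of a function on all branches at once. Set $B=4\beta$ and $k=2r-2$.

\begin{definition}
An element $f\in A$ has type $(m,H)$ if, for every $i$,
\[
f_i=t^m\sum_{l\geq0}c_{i,l}\,x^l\qquad\text{with}\qquad|c_{i,l}|\leq HB^l.
\]
Its leading vector, relative to $m$, is then $(c_{1,0},\dots,c_{N,0})\in\Z^N$.
\end{definition}

Entries of the leading vector may be zero. An element of type $(m,H)$ also has type $(m',H')$ whenever $m'\geq m$ and $H'\geq H$.

\begin{proposition}\label{prop:many}
There is a constant $H_0$, independent of $N$, such that for every $H\geq H_0$ the elements of type $(k,H)$ have at least $H^{2N/3}$ different leading vectors.
\end{proposition}

\begin{proof}
The functions will come from regular differentials. We first show that few differentials vanish on the divisor $D=\infty_1+\dots+\infty_N$.

\begin{lemma}\label{lem:rank}
The map $H^0(X,\Omega^1)\to\Q^N$ that sends $\omega$ to the values of $\omega/dx$ at $\infty_1,\dots,\infty_N$ has rank $\rho\geq7N/10$.
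\end{lemma}

\begin{proof}
Let $V=H^0(X,\mathcal{O}(D))$. By Riemann--Roch, $\rho=N+1-\dim V$. As $N\geq20$, it is enough to prove that $\dim V\leq N/4+2$.

The space $V$ contains $1$ and $t$ and is Galois stable. It therefore generates a Galois subextension $L'/\Q(t)$, say of degree $N'$ and genus $g'$. If $N'\leq N/4$, we are done, because $\dim V\leq N'+1$. Otherwise $\Gal(L/L')$ has order at most $2$. Inertia groups over roots of different $q_j$ are distinct, since they act differently on $\sqrt{q_1},\dots,\sqrt{q_r}$. So $L'$ is ramified over at least $2r-2$ points, and $2g'\geq(r-3)N'$.

In this case $\dim V\geq3$, and $V$ maps the curve of $L'$ birationally onto a nondegenerate curve of degree $N'$ in a projective space of dimension $\dim V-1$. Castelnuovo's bound \cite[III, \S2]{ACGH} gives $2g'\leq N'^2/(\dim V-2)$. Hence $\dim V-2\leq N'/(r-3)\leq N/4$.
\end{proof}

We return to Proposition \ref{prop:many}. Embed $X$ in its Jacobian $J$ using the point $\infty_1$. Let $\Omega\subset H^0(X,\Omega^1)$ be the pullback of the lattice of invariant differentials on the N\'eron model of $J$. Since $\mathcal{U}$ is smooth over $\Z$, the embedding extends to a morphism from $\mathcal{U}$ to the N\'eron model. Hence each $\omega\in\Omega$ is regular on $\mathcal{U}$. In particular, its expansions
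\[
\omega=\sum_{l\geq0}b_{i,l}(\omega)\,x^l\,dx\qquad\text{at }\infty_i
\]
have integer coefficients, and $\omega/dt\in A[1/F]$. The function $f_\omega=-F\omega/dt$ has no poles on $X$ away from $D$, so $f_\omega\in A$ by \eqref{eq:intersect}. Explicitly,
\begin{equation}\label{eq:fomega}
(f_\omega)_i=t^k\cdot x^{2r}F(1/x)\cdot\sum_{l\geq0}b_{i,l}(\omega)\,x^l.
\end{equation}

Give $\Omega\otimes\R$ the Euclidean norm $\|\omega\|^2=\frac{\sqrt{-1}}{2}\int_{X(\CC)}\omega\wedge\bar\omega$. The associated Hermitian form is real on $\Omega$, since $X$ is defined over $\R$. Thus $-\log\covol(\Omega)$ is the Faltings height of $J/\Q$, up to a constant multiple of $g$ coming from the normalization. This height is at least the stable Faltings height. By a theorem of Bost, the stable height of any $g$-dimensional abelian variety is at least $-\frac{g}{2}\log(2\pi^2)$; see \cite[Corollaire 8.4]{GR}. In view of \eqref{eq:genus}, we get
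\begin{equation}\label{eq:covol}
\covol(\Omega)\leq C_1^N.
\end{equation}

Next consider the symmetric convex set
\[
\mathcal{K}=\big\{\omega\in\Omega\otimes\R\;\big|\;|b_{i,l}(\omega)|\leq4\beta B^l\ \text{for all }i,l\big\}.
\]
By \eqref{eq:genus}, a regular differential is determined by its coefficients $b_{i,l}$ with $l<r$, so $\mathcal{K}$ is compact. Integrating over the $i$-th branch gives
\[
|b_{i,l}(\omega)|\leq\sqrt{l+1}\,\beta^{l+1}\|\omega\|\leq\beta(2\beta)^l\|\omega\|.
\]
By Chebyshev's inequality, the slab $|b_{i,l}|\leq4\beta B^l$ therefore has standard Gaussian measure at least $1-4^{-l-2}$. \v{S}id\'ak's lemma \cite{Sidak} states that the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. As the Gaussian density is at most $1$, we obtain
\[
\vol(\mathcal{K})\geq\prod_{l\geq0}\big(1-4^{-l-2}\big)^N\geq2^{-N}.
\]
Let $T\geq1$. By \eqref{eq:covol} and van der Corput's form of Minkowski's theorem \cite{GL},
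\[
\#(\Omega\cap T\mathcal{K})\geq\frac{\vol(T\mathcal{K})}{2^g\covol(\Omega)}\geq C_2^{-N}T^g.
\]

The kernel of the map in Lemma \ref{lem:rank} has dimension $g-\rho$. We may choose $g-\rho$ of the forms $b_{i,l}$ with $l<r$ as coordinates on it. Each of them takes at most $C_3T$ values on $\Omega\cap T\mathcal{K}$. So at most $(C_3T)^{g-\rho}$ elements of $\Omega\cap T\mathcal{K}$ share a given vector $(b_{i,0})_i$, and the number of these vectors is at least $C_4^{-N}T^{7N/10}$.

Finally, \eqref{eq:fomega} shows that for $\omega\in\Omega\cap T\mathcal{K}$ the function $f_\omega$ has type $(k,C_5T)$ and leading vector $(b_{i,0}(\omega))_i$. Take $T=H/C_5$. Since $7/10>2/3$, the proposition follows.
\end{proof}

What matters in Proposition \ref{prop:many} is that the exponent exceeds $N/2$. This has two consequences. The first will fix the degree of our divisor, and the second will make it irreducible.

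\begin{proposition}\label{prop:two}
There is a constant $H$, independent of $N$, with the following properties.
\begin{enumerate}
\item For every integer $n$, there are $y_1,y_2\in A$ of type $(k,H)$ such that the total number of nonzero entries in their two leading vectors is congruent to $n$ modulo $N$.
\item For every $I\subset\{1,\dots,N\}$ with $|I|\leq N/2$, there is a nonzero $f\in A$ of type $(5k,H)$ such that $f_i\in x\Z[[x]]$ for all $i\in I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T\geq H_0$ be a large integer. Choose a set $\mathcal{Y}$ of at least $T^{2N/3}$ elements of type $(k,T)$ with pairwise distinct leading vectors.

Delsarte's inequality \cite{Delsarte} states that if the Hamming distances between distinct words of a code, of length $N$ over an alphabet of $q$ letters, take $d$ values, then the code has at most $\sum_{j=0}^{d}\binom{N}{j}(q-1)^j$ words. Applied to the leading vectors of $\mathcal{Y}$, it gives
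\[
T^{2N/3}\leq2^N(2T+1)^d.
\]
Hence $d>N/2$ once $T$ exceeds an absolute constant. The distances lie in $\{1,\dots,N\}$, so they occupy more than half of the residue classes modulo $N$. Every class is therefore a sum of two of them. Each distance is the number of nonzero entries in the leading vector of a difference of two elements of $\mathcal{Y}$, and such a difference has type $(k,2T)$. This gives statement 1.

For statement 2, consider the sums $\sum_{\nu=1}^{4k}t^\nu y^{(\nu)}$ with $y^{(\nu)}\in\mathcal{Y}$. They have type $(5k,4kT)$. Different tuples give different sums, as one sees from the leading vectors at the largest index where the tuples differ. So there are at least $T^{8kN/3}$ sums. On the other hand, the coefficients of $t^{5k},\dots,t,1$ on the branches in $I$ can be chosen in at most
\[
\big(9kTB^{5k}\big)^{(5k+1)N/2}
\]
ways. As $k>3$, we have $8k/3>(5k+1)/2$. Thus if $T$ is large in terms of $r$, two of the sums have the same coefficients, and we let $f$ be their difference. Both statements now hold with $H=8kT$.
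\end{proof}

\section{Totally Split Fields and Their Discriminants}\label{sec:fields}

We now use these functions to prove the main theorem. Three parts of the argument have classical models. We obtain real zeros by perturbing a polynomial with well separated real roots, as in the work of Robinson \cite{Robinson}. We obtain irreducibility by specializing at a number that is large at a single prime, as in Runge's method and its extensions by Sprind\v{z}uk and Bombieri \cite{Bombieri}. To make the choice of that prime independent of the curve, we use its ramification to bound all Taylor coefficients of an auxiliary function. This is an elementary counterpart of the positivity of the normal bundle in the Lefschetz theorems of Nori \cite{Nori} and Bost \cite{Bost}.

\Main*

\begin{proof}
Constants may now depend on $S$, but never on $n$. Let $s$ be the product of the finite primes in $S$, and put $h_0=s+1/s\in\Z[1/s]$. Then $|h_0|_v>1$ for every $v\in S$. We fix an embedding $\bar\Q\subset\CC_v$ for each place $v$.

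We may assume that $n\geq2^{r+1}k$. Choose the power of two $N\geq2^r$ with $2kN\leq n<4kN$, and let $X$ and $A$ be as in Section \ref{sec:curves}. Take $y_1,y_2$ as in Proposition \ref{prop:two}, with leading vectors $(u_{1,i})_i$ and $(u_{2,i})_i$. Let $d\leq2N$ be the total number of their nonzero entries. Then
\[
m=\frac{n-d}{N}-(2k-2)
\]
is an integer with $0\leq m\leq2k+1$. Setting $m_i=2k-2+m+\#\{j\mid u_{j,i}\neq0\}$ and $M=4k+1$, we have
\begin{equation}\label{eq:mi}
m_1+\dots+m_N=n\qquad\text{and}\qquad2r\leq m_i\leq M.
\end{equation}

\medskip
\textbf{Step 1: A function of degree $n$ whose zeros are split at $S$.}
We use the following consequence of Rouch\'e's theorem and its non-archimedean analogue. Let $z_0\in\Q_v$ be a simple root of $\Psi\in\Q_v[z]$, and let $\Delta\subset\CC_v$ be a small closed disc about $z_0$. Then any analytic function defined over $\Q_v$ that is close enough to $\Psi$ on $\Delta$ has exactly one zero in $\Delta$. This zero is simple and lies in $\Q_v$.

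Define the polynomials
\[
\tau_1=\prod_{\nu=1}^{k-1}(z-\nu),\qquad\tau_2=\prod_{\nu=1}^{k-1}(z-k-\nu),\qquad\tau_3=\prod_{\nu=1}^{m}(z-2k-\nu).
\]
Fix $u\in\Z$, $j\in\{1,2\}$ and $v\in S$, and let $Z$ run through the powers of $h_0$. For large $Z$, the polynomial $uz^k+Z\tau_j$ has $k-1$ roots in $\Q_v$ that tend to the roots of $\tau_j$. If $u\neq0$, it has one more root. That root also lies in $\Q_v$, and it tends to infinity, since the sum of the roots is $-Z/u$. Thus, choosing first $Z_1$ and then $Z_2$ among the powers of $h_0$, we can arrange that each of the finitely many polynomials
\begin{equation}\label{eq:models}
(u_1z^k+Z_1\tau_1)(u_2z^k+Z_2\tau_2)\,\tau_3,\qquad u_1,u_2\in\Z\cap[-H,H],\quad0\leq m\leq2k+1,
\end{equation}
has distinct nonzero roots, all in $\Q_v$, for every $v\in S$.

Let $h>HB$ be a large power of $h_0$, and set
\[
\Theta=\big(y_1+Z_1h^k\tau_1(t/h)\big)\big(y_2+Z_2h^k\tau_2(t/h)\big)\cdot h^m\tau_3(t/h)\ \in A[1/s].
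\]
Consider the factor containing $y_j$ at the point $\infty_i$. If $u_{j,i}\neq0$, its leading term is $u_{j,i}t^k$. Otherwise its leading term is $(Z_jh+c)t^{k-1}$ for an integer $c$ with $|c|\leq HB$. Hence
\[
\Theta_i=\lambda_it^{m_i}+\text{lower powers of }t,
\]
where $\lambda_i$ belongs to a finite set of nonzero elements of $\Z[1/s]$ that does not depend on $n$.

Substitute $t=hz$ in the $i$-th expansion of $h^{-k}y_j$. The result is
\[
z^k\Big(u_{j,i}+\sum_{l\geq1}c_l(hz)^{-l}\Big),\qquad c_l\in\Z,\quad|c_l|\leq HB^l.
\]
Let $v\in S$ and let $\kappa\in\Q$ satisfy $|\kappa|_v\leq1$. It follows that as $h$ grows, $h^{-2k-m}(\Theta_i+\kappa)$ tends to the polynomial \eqref{eq:models} with $u_j=u_{j,i}$, on small discs about the roots of that polynomial. The convergence is uniform in $n$, $i$ and $\kappa$, and the polynomial has degree $m_i$. We may therefore fix $h$, independently of $n$ and $\kappa$, so that $\Theta+\kappa$ has $m_i$ distinct $\Q_v$-rational zeros on the $i$-th branch at $v$, for all $i$ and all $v\in S$. At these zeros $|t|_v$ is bounded by a constant. We may also assume that $|t|_v\geq2B+1$ at them when $v=\infty$.

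Let $\Lambda$ be a positive integer prime to $s$ that is divisible in $\Z[1/s]$ by all possible values of $\lambda_i$. Let $p\nmid s\Lambda$ be a prime, to be chosen in Step 3. Put
\[
Q=p\Lambda\qquad\text{and}\qquad a=Q\Theta+1\in A[1/s].
\]
By \eqref{eq:mi}, the function $a$ has degree $n$. Taking $\kappa=1/Q$, we see that the zeros found above are all of its zeros. Thus $a$ has $n$ simple zeros, and all of them are $\Q_v$-rational for each $v\in S$. None lies over a root of $F$, so $t-t(P)$ is a local parameter at each zero $P$.

\medskip
\textbf{Step 2: The zeros at the remaining primes.}
The norm $\Nm_{L/\Q(t)}(a)=\prod_ia_i$ lies in $\Z[1/s][t]$ and has leading coefficient $Q^N\prod_i\lambda_i$. So if $P$ is a zero of $a$, then $t(P)$ is integral over $\Z[1/sQ]$. Consequently,
\begin{equation}\label{eq:good}
|f(P)|_\ell\leq1\qquad\text{for all }f\in A\text{ and all }\ell\nmid sQ.
\end{equation}

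Now let $\ell\mid Q$. The series $x^{m_i}a_i\in\Z_\ell[[x]]$ is congruent to $x^{m_i}$ modulo $\ell$ and has constant term $Q\lambda_i$. By the Weierstrass preparation theorem, it is a unit times a distinguished polynomial $E_i\in\Z_\ell[x]$ of degree $m_i$. The roots $\xi$ of $E_i$ satisfy $|Q\lambda_i|_\ell\leq|\xi|_\ell<1$. By \eqref{eq:mi}, the corresponding points $P_i(\xi)$ account for all the zeros of $a$. For $\ell=p$, the polynomials $E_i$ are Eisenstein. For $\ell\mid\Lambda$, we have $|t(P)|_\ell\leq|\Lambda|_\ell^{-2}$ at every zero $P$.

Let $\Sigma$ consist of $S$ and the primes dividing $\Lambda$. At each $v\in\Sigma$, every zero $P$ of $a$ lies on a branch, and $|t(P)|_v$ is bounded independently of $n$ and $p$. We claim that there is a constant $C_6$, also independent of $n$ and $p$, such that
\begin{equation}\label{eq:bad}
\big|(F^j\partial_jf)(P)\big|_v\leq C_6^{\,j+1}\qquad\text{for all $v\in\Sigma$, all $j\geq0$ and all $f$ of type $(5k,H)$}.
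\end{equation}
For finite $v$, this holds because the expansions of $F^j\partial_jf$ lie in $t^{5k+2rj}\Z[[x]]$. For $v=\infty$, we have $|f_i|\leq2H|t|^{5k}$ whenever $|t|\geq2B$, and we apply Cauchy's estimate on the disc of radius $1$ about $t(P)$.

\medskip
\textbf{Step 3: Irreducibility.}
We now fix $p$, independently of $n$, so that $p^{1/M}>C_6^{|\Sigma|}$.

\begin{lemma}\label{lem:irred}
The zeros of $a$ form a single orbit under $\Gal(\bar\Q/\Q)$.
\end{lemma}

\begin{proof}
We work with the branches at $p$. Since $E_i$ is irreducible over $\Q_p$, the zeros on the $i$-th branch are conjugate. So each orbit $O$ consists of all the zeros on the branches in some set $I\subseteq\{1,\dots,N\}$. If there is more than one orbit, we can choose $O$ with $|I|\leq N/2$.

Let $f$ be the nonzero function attached to $I$ by Proposition \ref{prop:two}. It has the same order of vanishing $j\geq0$ at all points of $O$. By Lemma \ref{lem:ring}, the function $\eta=F^j\partial_jf$ lies in $A$. It vanishes at no point of $O$, so $\prod_{P\in O}\eta(P)$ is a nonzero rational number.

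Let $P=P_i(\xi)\in O$, so that $i\in I$ and $|\xi|_p=p^{-1/m_i}$. The series $f_i\in x\Z_p[[x]]$ vanishes to order $j$ at the roots of $E_i$. By Weierstrass division, $f_i=xE_i^{\,j}G$ for some $G\in\Z_p[[x]]$. As $dx/dt=-x^2$, this gives
\[
(\partial_jf)(P)=\xi\,G(\xi)\big(-\xi^2E_i'(\xi)\big)^j.
\]
We have $|E_i'(\xi)|_p\leq|\xi|_p^{m_i-1}$ because $E_i$ is Eisenstein. Moreover, $|F(1/\xi)|_p=|\xi|_p^{-2r}$. Hence \eqref{eq:mi} yields
\[
|\eta(P)|_p\leq|\xi|_p^{\,1+j(m_i+1-2r)}\leq p^{-(j+1)/M}.
\]
Combining this with \eqref{eq:good}, \eqref{eq:bad} and the product formula, we obtain
\[
1\leq\Big(C_6^{|\Sigma|}\,p^{-1/M}\Big)^{(j+1)|O|},
\]
contrary to the choice of $p$.
\end{proof}

Fix a zero $P$ of $a$, and let $K=\Q(P)$. By Lemma \ref{lem:irred}, the field $K$ has degree $n$. By Step 1, every place of $S$ splits completely in $K$.

\medskip
\textbf{Step 4: The discriminant.}
Let $R=\Z[1/sQ]$, let $\mathcal{O}=\mathcal{O}_K\otimes R$, and put $\delta=(F\partial_1a)(P)$. By Lemma \ref{lem:ring} and \eqref{eq:good}, we have $\delta\in\mathcal{O}$. Also $\delta\neq0$, since $P$ is a simple zero. The following lemma is a form of the adjunction formula.

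\begin{lemma}\label{lem:different}
The different of $\mathcal{O}$ over $R$ divides $\delta$.
\end{lemma}

\begin{proof}
Let $\gamma\in K$ satisfy $\Tr_{K/\Q}(\gamma\mathcal{O})\subseteq R$. We must show that $\gamma\delta\in\mathcal{O}$. Write $A_R=A\otimes R$, and note that $f(P)\in\mathcal{O}$ for all $f\in A_R$. The map
\[
A_R\to R((x))/R[t],\qquad f\mapsto\sum_{l\geq0}\Tr_{K/\Q}\big(\gamma f(P)\,t(P)^l\big)\,x^{l+1}
\]
is $R[t]$-linear and vanishes on $aA_R$. Since $A_R$ is projective, it lifts to an $R[t]$-linear map $\psi:A_R\to R((x))$. Then $f\mapsto\psi(af)$ takes values in $R[t]$, so it equals $f\mapsto\Tr_{L/\Q(t)}(wf)$ for some $w$ in the trace dual of $A_R$. By Lemma \ref{lem:ring}, we have $Fw\in A_R$. Extending $\psi$ linearly over $\Q(t)$, we find that $\psi(f)=\Tr_{L/\Q(t)}(wf/a)$.

The coefficient of $x$ in the expansion of this rational function at infinity is the sum of its residues at finite points. This is the sum of the residues of $(wf/a)\,dt$ on $X\setminus D$. The differential $w\,dt$ is regular there, because $w$ lies in the inverse different of $A\otimes\Q$. So only the zeros of $a$ contribute, and
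\[
\Tr_{K/\Q}\big(\gamma f(P)\big)=\Tr_{K/\Q}\left(\frac{w(P)f(P)}{(\partial_1a)(P)}\right)\qquad\text{for all }f\in A_R.
\]
The values $f(P)$ span $K$. Hence $\gamma\delta=(Fw)(P)\in\mathcal{O}$.
\end{proof}

The function $a$ is one of finitely many polynomials in $t$, $y_1$ and $y_2$. Applying \eqref{eq:bad} to $y_1$ and $y_2$ with $j=0,1$, we see that all conjugates of $\delta$ are bounded by a constant at each $v\in\Sigma$. The same is true at $p$, since the expansions of $F\partial_1a$ lie in $t^{M+2r}\Z_p[[x]]$ and $|t|_p\leq p$ at every zero of $a$. Lemma \ref{lem:different} and the product formula now give
\[
\prod_{\ell\nmid sQ}\ell^{\,\ord_\ell(d_K)}\leq\prod_{\ell\nmid sQ}\big|\Nm_{K/\Q}(\delta)\big|_\ell^{-1}=\prod_{v\in\Sigma\cup\{p\}}\big|\Nm_{K/\Q}(\delta)\big|_v\leq C_7^{\,n}.
\]
The primes dividing $s$ are unramified in $K$. If $\ell\mid Q$, then by Step 2 each completion of $K$ above $\ell$ is generated by a root of some $E_i$, and so has degree at most $M$. There are only finitely many such extensions of $\Q_\ell$. Hence $\ord_\ell(d_K)\leq C_8n$ for all $\ell\mid Q$. Altogether $\rd(K)\leq C_7Q^{C_8}$, and this bound does not depend on $n$.
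\end{proof}

It remains to deduce the corollary stated in the introduction.

\Forms*

\begin{proof}
Write $C_\infty$ for the constant of Theorem \ref{thm:main} with $S=\{\infty\}$. Let $K$ be a totally real field of degree $n$ with $\rd(K)\leq C_\infty$. Let $\sigma_1,\dots,\sigma_n$ be its embeddings and $\alpha_1,\dots,\alpha_n$ an integral basis. The forms
\[
L_i(u)=d_K^{-1/(2n)}\,\sigma_i(u_1\alpha_1+\dots+u_n\alpha_n)
\]
have determinant $1$, after changing one sign if necessary. A nonzero algebraic integer has norm at least $1$ in absolute value. So $|L_1(u)\cdots L_n(u)|\geq d_K^{-1/2}\geq C_\infty^{-n/2}$ for all nonzero $u\in\Z^n$.

For the second statement, write $r_1+2r_2=2n$ and keep the same field $K$. By Theorem \ref{thm:main}, we may assume that $r_2\geq1$. A theorem of Chalk \cite{Chalk} states that a lattice in $\R^n$ has a point in any given open orthant at which the absolute value of the product of the coordinates is at most the covolume. Hence there is $\alpha\in\mathcal{O}_K$ that is negative at exactly $r_2$ embeddings and satisfies $|\Nm_{K/\Q}(\alpha)|\leq d_K^{1/2}$. The field $K(\sqrt\alpha)$ has signature $(r_1,r_2)$. Its discriminant is at most $4^nd_K^{5/2}$ in absolute value, so its root discriminant is at most $2C_\infty^{5/4}$.
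\end{proof}

\begin{remark}
The constants in our proof are enormous, beginning with the integer $r$ in \eqref{eq:r}. They do not compete with those of \cite{Martinet,HM} in the degrees where class field towers are available.
\end{remark}

Several questions remain. We have not treated all signatures in odd degree. Delsarte's inequality controls the number of branches on which a function has an extra pole, but it does not let us single out one branch. So the method does not produce, for example, fields of prime degree with exactly one complex place. Is the least root discriminant bounded over all signatures? Finally, now that $M_S(n)$ is known to be bounded, one may ask whether it converges as $n\to\infty$, or whether prime degrees force a larger constant than powers of two.

\end{document}
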